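\documentclass[a4paper,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{lmodern}

\newcommand{\R}{\ensuremath{\mathbb{R}}}
\newcommand{\Z}{\ensuremath{\mathbb{Z}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\dist}{\mathrm{dist}}
\renewcommand\epsilon\varepsilon

\theoremstyle{definition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\title[Growth of cocycles and fixed point properties]{On the growth of measurable cocycles and fixed point properties for higher rank Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
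Let a higher rank simple Lie group, or a lattice in such a group, act ergodically on a probability space. We prove that every measurable cocycle over this action, with values in any standard Borel group with a length function, is cohomologous to a cocycle that grows at most linearly. The estimate holds for all group elements simultaneously, and its additive error has an exponential moment. No integrability is assumed. The theorem of Lubotzky, Mozes and Raghunathan on the word metric of lattices is the special case of the identity cocycle over a point. As applications, we obtain measurable versions of the fixed point theorem conjectured by Bader, Furman, Gelander and Monod and of the fixed point theorem given by Lafforgue's strong property (T). Every cocycle of affine isometries of a superreflexive Banach space has an invariant section, and so does every affine cocycle on a Hilbert space whose linear part has a small exponential growth rate in probability.
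\end{abstract}

\maketitle

\section{Introduction and statement of the main results}\label{sec=introduction}

Simple Lie groups of higher rank have fixed point properties that go far beyond Kazhdan's property (T). Bader, Furman, Gelander and Monod conjectured that all their affine isometric actions on superreflexive Banach spaces have fixed points \cite{bfgm}. Lafforgue's strong property (T) \cite{lafforgue} produces fixed points even for actions that are not isometric, provided that the linear part has small exponential growth. De Laat, Mimura and de la Salle established both properties for a large class of Banach spaces when the rank is high enough \cite{dlmdls}. The conjecture has since been proved by Oppenheim \cite{oppenheim} and by de Laat and de la Salle \cite{dldls}, and Yao recently obtained strong property (T) for $\SL(3,\R)$ with respect to all spaces of nontrivial type \cite{yao}.

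In geometry and dynamics one often has a cocycle over a measure preserving action instead of an action on a Banach space. To apply the above theorems, one lets the group act on a space of $L^p$-sections, and this requires bounds on the cocycle. The difficulty is already visible for non-cocompact lattices. In \cite{dlmdls}, the fixed point property is passed to these lattices by means of Shalom's integrability theorem \cite{shalom}, and strong property (T) is left open for them. The later solution by de la Salle \cite{delasalle} needs exponential integrability. Both integrability results rest on the theorem of Lubotzky, Mozes and Raghunathan \cite{lmr}, whose proof uses arithmeticity. For other cocycles, boundedness or integrability is commonly imposed as a hypothesis (see e.g.~\cite{fishermargulis}).

The purpose of this article is to show that in higher rank such bounds are automatic, for all cocycles and in a pointwise form.

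Throughout, $G$ is a connected simple Lie group with finite centre and real rank at least $2$, and $\Lambda$ denotes either $G$ or a lattice in $G$. We put $\ell(g)=\dist(o,go)$, where $o$ is a point of the symmetric space of $G$. The group $\Lambda$ acts in a Borel way on a standard probability space $(\Omega,\mu)$, and $\mu$ is invariant and ergodic. The target of our cocycles is a standard Borel group $H$ with a length function, i.e.~a Borel map $|\cdot|\colon H\to[0,\infty)$ such that $|e|=0$, $|h^{-1}|=|h|$ and $|hh'|\leq|h|+|h'|$. For instance, $H$ can be a finitely generated group with its word length, or a Polish group acting continuously by isometries on a metric space, with $|h|$ the displacement of a base point. It can also be the group $\GL(X)$ of a separable Banach space $X$, with $|h|=\log\max(\|h\|,\|h^{-1}\|)$.

We define the \emph{growth rate} of a cocycle $\alpha\colon\Lambda\times\Omega\to H$ by
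\[
 \chi(\alpha)=\inf\Big\{\chi>0 \;\Big|\; \lim_{\ell(g)\to\infty}\mu\{\omega \mid |\alpha(g,\omega)|>\chi\,\ell(g)\}=0\Big\}\in[0,\infty].
\]
This number depends only on the cohomology class of $\alpha$.

\begin{thmA}\label{thm=growth}
There exist constants $C\geq 1$ and $c>0$, depending only on $(G,\ell)$, with the following property. Every cocycle $\alpha\colon\Lambda\times\Omega\to H$ has finite growth rate. Moreover, for every $\chi>\chi(\alpha)$ there are a cocycle $\beta$ cohomologous to $\alpha$ and a Borel function $T\colon\Omega\to[0,\infty]$ with $\int e^{cT}d\mu<\infty$ such that
\begin{equation}\label{eq=main}
 |\beta(g,\omega)|\leq C\chi\,\big(\ell(g)+T(\omega)\big)\quad\textrm{for all }g\in\Lambda\textrm{ and }\omega\in\Omega.
\end{equation}
\end{thmA}

\begin{rem}\label{rem=growth}\mbox{}
\begin{enumerate}[(i)]
\item The theorem also says something about $\alpha$ itself. For every $\epsilon>0$ there is a set $E$ with $\mu(E)>1-\epsilon$ such that $|\alpha(g,\omega)|-C\chi\ell(g)$ is bounded above on $\{(g,\omega)\mid \omega\in E,\ g\omega\in E\}$.
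\item Let $\Gamma$ be a lattice in $G$, let $\Omega$ be a point, and let $\alpha$ be the identity of $\Gamma$, with the word length on the target. Then \eqref{eq=main} says that $\Gamma$ is undistorted in $G$, which is the theorem of \cite{lmr} for simple Lie groups. Applied to the return cocycle $G\times G/\Gamma\to\Gamma$, it gives the integrability results of \cite{shalom} and \cite{delasalle} for these lattices. We use neither arithmeticity nor reduction theory.
\item The function $T$ does not depend on $g$, and the slope in \eqref{eq=main} is controlled by the growth in probability. Thus the typical growth of a cocycle bounds its growth along all group elements, including the exceptional ones. In particular, if $\chi(\alpha)=0$, the slope can be taken arbitrarily small. For derivative cocycles, a passage between exceptional and typical growth is a main step in the work of Brown, Fisher and Hurtado on Zimmer's conjecture (see \cite{bfh}), where it is carried out with homogeneous dynamics.
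\item The theorem fails in real rank one, since non-cocompact lattices are then distorted \cite[3.G]{gromov}.
\item The exponential tail of $T$ is optimal up to the value of $c$. Consider the return cocycle of $\Gamma=\SL(3,\Z)$. For some $A>0$ and all large $r$, the points $z\in G/\Gamma$ whose stabiliser contains at least $e^r$ elements with $\ell\leq1$ form a set of measure at least $e^{-Ar}$. Every cohomologous cocycle $\beta(\cdot,z)$ is injective on the stabiliser of $z$, and balls in $\Gamma$ grow at most exponentially. Hence $1+T(z)$ is at least a constant multiple of $r$ on this set.
\end{enumerate}
\end{rem}

For linear cocycles on a Hilbert space, the function $T$ can be removed.

\begin{corA}\label{cor=bounded}
Let $\mathcal H$ be a separable Hilbert space. Every cocycle $\Lambda\times\Omega\to\GL(\mathcal H)$ is cohomologous to a cocycle $\beta$ such that, for some $A>0$, we have $\|\beta(g,\omega)\|\leq e^{A\ell(g)}$ for all $g\in\Lambda$ and all $\omega$ in an invariant conull set.
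\end{corA}

We now turn to fixed points. All Banach spaces are real. Let $\Aff(X)=X\rtimes\GL(X)$ be the affine group of a separable Banach space $X$. An \emph{invariant section} of a cocycle $\alpha\colon\Lambda\times\Omega\to\Aff(X)$ is a measurable map $\xi\colon\Omega\to X$ such that, for every $g\in\Lambda$, we have $\alpha(g,\omega)\xi(\omega)=\xi(g\omega)$ for almost every $\omega$. Our first application is the measurable form of the conjecture of Bader, Furman, Gelander and Monod.

\begin{thmA}\label{thm=isometric}
Let $X$ be a separable superreflexive Banach space. Every cocycle from $\Lambda\times\Omega$ to the group of affine isometries of $X$ has an invariant section.
\end{thmA}

For Hilbert spaces and discrete groups, a statement of this kind holds under property (T) alone \cite{anantharaman}. That argument relies on kernels of negative type, which are not available for general $X$.

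The second application is a measurable form of the fixed point theorem that follows from strong property (T). It uses both the control of the slope and the exponential moment in Theorem \ref{thm=growth}.

\begin{thmA}\label{thm=strong}
Let $X$ be a separable Banach space, and suppose that one of the following conditions holds:
\begin{enumerate}[(a)]
\item $X$ is isomorphic to a subspace of a superreflexive Banach lattice (for example, $X$ is a Hilbert space);
\item $X$ has nontrivial type, and the Lie algebra of $G$ contains $\mathfrak{sl}(3,\R)$.
\end{enumerate}
Then there exists $\chi_0>0$, depending only on $(\Lambda,\ell)$ and $X$, such that every cocycle $\Lambda\times\Omega\to\Aff(X)$ whose linear part has growth rate less than $\chi_0$ has an invariant section.
\end{thmA}

\begin{rem}\mbox{}
\begin{enumerate}[(i)]
\item Strong property (T) asks for a uniform bound $\|\pi(g)\|\leq Le^{s\ell(g)}$. In Theorem \ref{thm=strong}, this is replaced by an asymptotic bound in probability. The logarithm of the norm of the linear part need not be integrable, and nothing is assumed about the translation part.
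\item When $\Omega$ is a point, Theorems \ref{thm=isometric} and \ref{thm=strong} are known, and our proofs use the results of \cite{dldls} and \cite{delasalle} recalled in Section \ref{subsec=known}. We do not enlarge the classes of Banach spaces covered there. The preprint \cite{yao} is needed only for case (b) of Theorem \ref{thm=strong}. Theorem \ref{thm=growth} and Corollary \ref{cor=bounded} are independent of all these results.
\end{enumerate}
\end{rem}

Let us describe the proof of Theorem \ref{thm=growth}. A cocycle defines a stationary random pseudometric on $G$. In higher rank, two points at distance about $t$ from the origin can be joined by a path of length $O(t)$ that stays far from the origin. We randomise such a path so that each of its vertices has a very diffuse law. By the decay of matrix coefficients, the expected cost of the path is then close to its space average, outside a subset of $\Omega$ of exponentially small measure. We use this estimate twice. At a fixed scale $t$, it allows us to correct the cocycle at the rare places where it is very large, and an iteration makes the cocycle square integrable. At all dyadic scales together, it is strong enough for a union bound over exponentially many group elements, and this yields \eqref{eq=main}.

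Several of these ingredients have predecessors. The closest is the proof of the theorem of \cite{lmr} by Leuzinger and Young \cite{leuzingeryoung}, who join two points inside a random flat and use the structure of the cusps to bound the cost of deep excursions. For an arbitrary cocycle no such a priori bound is available. The existence of short detours is the linear divergence of higher rank symmetric spaces (see \cite{drutumozessapir}). That spectral gap forces exponentially small cusps is an observation of Maucourant, presented in \cite{delasalle}. The correction step is inspired by the local correction arguments for high-dimensional expanders of Kaufman, Kazhdan and Lubotzky \cite{kkl}.

Section \ref{sec=preliminaries} collects the background material. The random detours are constructed in Section \ref{sec=detours}. We reduce to square integrable cocycles in Section \ref{sec=square}, and we prove Theorem \ref{thm=growth} and Corollary \ref{cor=bounded} in Section \ref{sec=linear}. Theorems \ref{thm=isometric} and \ref{thm=strong} are proved in Section \ref{sec=fixed}.

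\section{Preliminaries}\label{sec=preliminaries}

\subsection{Balls in $G$}\label{subsec=balls}
Let $K$ be the stabiliser of $o$, which is a maximal compact subgroup of $G$, and let $m_K$ be its Haar probability measure. The function $\ell$ is proper, symmetric, subadditive and $K$-bi-invariant, and
\[
 \ell(xy^{-1})=\dist(x^{-1}o,y^{-1}o).
\]
The balls $B_r=\{g\in G\mid\ell(g)\leq r\}$ satisfy $B_{r+r'}=B_rB_{r'}$. The group $G$ is unimodular, and we normalise its Haar measure by $\mathrm{vol}(B_1)=1$. Since the volume of balls grows at most exponentially, we can fix $v>0$ such that for all $r\geq1$:
\begin{itemize}
\item $\mathrm{vol}(B_r)\leq e^{vr}$;
\item $B_r$ is covered by at most $e^{vr}$ sets of the form $B_1g$ with $g\in B_r$.
\end{itemize}
Let $\nu$ be the uniform probability measure on $B_1$. For every $t>0$, fix $a_t\in G$ with $\ell(a_t)=t$, and put
\[
 \lambda_t=\nu*\delta_{a_t}*\nu.
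\]
We identify absolutely continuous measures on $G$ with their densities.

\subsection{Decay of matrix coefficients}\label{subsec=decay}
We use two classical facts. Firstly, convolution by $m_K*\delta_x*m_K$ on $L^2(G)$ has norm at most $\Xi(x)$, where $\Xi$ is the Harish-Chandra function, and $\Xi$ decays exponentially (see \cite{chh}). Since $\nu=\nu*m_K$, there are $A_0,\kappa>0$ such that
\begin{equation}\label{eq=xi}
 \|\nu*\delta_x*m_K\|_{L^2(G)}\leq A_0e^{-\kappa\ell(x)}\quad\textrm{for all }x\in G.
\end{equation}

Secondly, by a theorem of Cowling \cite{cowlingcoefficients}, there is $p\in[2,\infty)$, depending only on $G$, such that all matrix coefficients of all unitary representations of $G$ without nonzero invariant vectors belong to $L^p(G)$. (The result is often stated for a dense set of vectors. In that form it implies that a fixed tensor power is contained in a multiple of the regular representation, and the Kunze--Stein phenomenon \cite{cowlingkunzestein} then gives the statement for all vectors, with a larger $p$.)

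Suppose that $G$ acts ergodically on $(\Omega,\mu)$, and apply this to the functions of mean zero in $L^2(\Omega)$. By the closed graph theorem, the $L^p$-norm of a coefficient is at most a constant $A_1$ times the product of the norms of the two vectors. If $p'$ is the conjugate exponent, then $\|\theta\|_{p'}\leq\|\theta\|_1^{1-2/p}\|\theta\|_2^{2/p}$ for functions $\theta$ on $G$. Hence H\"older's inequality gives
\begin{equation}\label{eq=mixing}
 \Big\|\int_G\theta(y)f(y\,\cdot)\,dy\Big\|_{L^2(\Omega)}\leq A_1\|\theta\|_2^{2/p}\|f\|_{L^2(\Omega)}
\end{equation}
whenever $\|\theta\|_1\leq1$ and $\int f\,d\mu=0$.

\subsection{Cocycles}\label{subsec=cocycles}
A cocycle is a Borel map $\alpha\colon\Lambda\times\Omega\to H$ satisfying $\alpha(gg',\omega)=\alpha(g,g'\omega)\alpha(g',\omega)$ for all $g,g',\omega$. We refer to \cite[Appendix B]{zimmer} for the relation with cocycles defined almost everywhere. A cocycle $\beta$ is cohomologous to $\alpha$ if
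\[
 \beta(g,\omega)=\varphi(g\omega)\alpha(g,\omega)\varphi(\omega)^{-1}
\]
for a Borel map $\varphi\colon\Omega\to H$. The distribution of $|\varphi(g\,\cdot)|$ does not depend on $g$, so that $\chi(\beta)=\chi(\alpha)$.

Let $\Lambda=G$. For $\omega\in\Omega$, define a pseudometric on $G$ by
\[
 d_\omega(x,y)=|\alpha(x,\omega)\alpha(y,\omega)^{-1}|.
\]
The cocycle identity gives
\begin{equation}\label{eq=equivariance}
 d_\omega(xg,yg)=d_{g\omega}(x,y)\quad\textrm{and}\quad d_\omega(by,y)=|\alpha(b,y\omega)|.
\end{equation}
In particular, for all $y_0,\dots,y_N\in G$,
\begin{equation}\label{eq=chain}
 d_\omega(y_0,y_N)\leq\sum_{i=1}^N|\alpha(y_iy_{i-1}^{-1},y_{i-1}\omega)|.
\end{equation}

We modify cocycles by moving the base point. For a Borel map $j\colon\Omega\to G$, let $\alpha^j$ be the cocycle obtained from $\alpha$ by means of $\varphi(\omega)=\alpha(j(\omega),\omega)$. Then
\begin{equation}\label{eq=move}
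 |\alpha^j(g,\omega)|=d_\omega\big(j(g\omega)g,\,j(\omega)\big).
\end{equation}
The maps $j$ will come from the following selection theorem \cite[Corollary 18.7]{kechris}. If $\lambda$ is a probability measure on $G$ and all sections of a Borel subset of $\Omega\times G$ have positive $\lambda$-measure, then this subset contains the graph of a Borel map.

We write $\|\alpha(g)\|_q$ for the norm of $|\alpha(g,\cdot)|$ in $L^q(\Omega)$. This is a subadditive function of $g$. We call $\alpha$ \emph{square integrable} if $\sup_{g\in B_3}\|\alpha(g)\|_2<\infty$. In that case $\|\alpha(g)\|_2=O(1+\ell(g))$, so that the \emph{mean growth rate}
\[
 \chi_1(\alpha)=\limsup_{\ell(g)\to\infty}\frac{\|\alpha(g)\|_1}{\ell(g)}
\]
is finite. For every $\chi>0$, the Cauchy--Schwarz inequality gives
\[
 \|\alpha(g)\|_1\leq\chi\ell(g)+\|\alpha(g)\|_2\,\mu\{|\alpha(g,\cdot)|>\chi\ell(g)\}^{1/2}.
\]
Therefore
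\begin{equation}\label{eq=meanrate}
 \chi_1(\alpha)\leq\chi(\alpha)\quad\textrm{if $\alpha$ is square integrable.}
\end{equation}

\subsection{Known fixed point theorems}\label{subsec=known}
The results of this subsection are used only in Section \ref{sec=fixed}. The first one is \cite[Theorem B]{dldls}, combined with the invariant renorming of superreflexive spaces from \cite[Proposition 2.3]{bfgm}.

\begin{thm}\label{thm=dldls}
Every continuous affine isometric action of $\Lambda$ on a superreflexive Banach space has a fixed point.
\end{thm}

A \emph{two-step representation} of $\Lambda$ \cite{delasalle} consists of Banach spaces $X_0,X_1,X_2$ and strongly continuous maps $\pi_i\colon\Lambda\to B(X_i,X_{i+1})$, for $i=0,1$, such that $\pi_1(g)\pi_0(g')$ depends only on $gg'$. This product is denoted by $\pi(gg')$.

\begin{thm}\label{thm=twostep}
Let $G$ and $X$ be as in Theorem \ref{thm=strong}, and put $Z=X\oplus_2\R$. There are $s>0$ and compactly supported probability measures $m_n$ on $\Lambda$ with the following property. Consider a two-step representation such that $X_1=L^2(\Omega;Z)$ for some probability space $\Omega$ and $\sup_g e^{-s\ell(g)}\|\pi_i(g)\|<\infty$ for $i=0,1$. Then there is $P\in B(X_0,X_2)$ such that $\pi(\delta_g*m_n)\to P$ in norm for every $g\in\Lambda$.
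\end{thm}

This is contained in \cite[Theorem 1.5]{delasalle}. The hypotheses of that theorem are H\"older estimates for certain averaging operators on vector-valued $L^2$-spaces, and by Fubini's theorem they pass from $X$ to $L^2(\Omega;Z)$. In case (a), they are verified in the discussion following \cite[Theorem 1.5]{delasalle}. In case (b), the required estimate is the main analytic result of \cite{yao}, applied to the complexification of $X$.

\section{Random detours}\label{sec=detours}

The assumption on the rank enters through the following lemma.

\begin{lem}\label{lem=detour}
Let $t\geq L\geq1$ and $N=\lceil16t/L\rceil$. For all $x,x'\in G$ with $\ell(x),\ell(x')\in[t/2,3t]$, there are $x_0=x,x_1,\dots,x_N=x'$ in $G$ such that $\ell(x_i)\geq t/2$ and $\ell(x_ix_{i-1}^{-1})\leq L$ for all $i$. They can be chosen as Borel functions $x_i=P_i(x,x')$.
\end{lem}
\begin{proof}
The points $x^{-1}o$ and $x'^{-1}o$ lie in a common flat $F$ of dimension at least $2$. Let $q$ be the point of $F$ nearest to $o$. The projection onto $F$ is $1$-Lipschitz, so $\dist(q,z)\leq\dist(o,z)$ for $z\in F$. In particular, our two points lie within distance $3t$ of $q$. The restriction of $\dist(o,\cdot)$ to $F$ is convex and minimal at $q$, so it is nondecreasing along every ray of $F$ starting at $q$.

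Move from $x^{-1}o$ outwards along such a ray to the sphere of radius $3t$ around $q$ in $F$. Then follow an arc of this sphere, and finally move inwards along a ray to $x'^{-1}o$. This path has length at most $(6+3\pi)t<16t$, and all its points are at distance at least $t/2$ from $o$. Cut it into $N$ pieces of equal length, and write the division points as $x_i^{-1}o$.

The set of all sequences $(x_0,\dots,x_N)$ as in the statement is compact. Its projection onto the pair of endpoints therefore has a Borel section.
\end{proof}

In the rest of this section and in Section \ref{sec=square}, we take $\Lambda=G$. We fix the constants
\[
 \gamma=\frac{\kappa}{4p}\qquad\textrm{and}\qquad\rho=\min\Big(\frac12,\frac{\gamma}{v}\Big),
\]
which depend only on $(G,\ell)$. For $L\geq1$, $q\in\{1,2\}$ and a Borel function $\Phi\colon G\times\Omega\to[0,\infty)$, put
\[
 \|\Phi\|_{L,q}=\sup_{b\in B_{L+2}}\|\Phi(b,\cdot)\|_{L^q(\Omega)}.
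\]
The next proposition is the main estimate of the article.

\begin{prp}\label{prp=chain}
For every $L\geq1$ there is a constant $A(L)$ such that the following holds. Let $t\geq\max(L,1/\rho)$, let $u\in\{t,2t\}$, and put $N=\lceil16t/L\rceil$. Let $\sigma$ be a probability measure on $B_{\rho t}$ with density at most $1$. Then there is a random sequence $y_0,\dots,y_N$ in $G$ such that:
\begin{enumerate}[(i)]
\item $y_0$ and $y_N$ are independent, with laws $\lambda_t$ and $\nu*\delta_{a_u}*\sigma$;
\item for every Borel function $\Phi\geq0$ with $\|\Phi\|_{L,2}<\infty$, the function
\[
 \Psi(\omega)=\mathbb E\sum_{i=1}^N\Phi(y_iy_{i-1}^{-1},y_{i-1}\omega)
\]
satisfies
\[
 \big\|(\Psi-N\|\Phi\|_{L,1})_+\big\|_{L^2(\Omega)}\leq A(L)e^{-\gamma t}\|\Phi\|_{L,2}.
\]
\end{enumerate}
\end{prp}
\begin{proof}
Take independent random variables $z,z',k,b_0,\dots,b_N$, where $z'$ has law $\sigma$, $k$ has law $m_K$, and all the others have law $\nu$. Both $\ell(a_tz)$ and $\ell(a_uz')$ lie in $[t/2,3t]$, so we can define
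\[
 x_i=P_i(a_tzk^{-1},a_uz'k^{-1})\,k\qquad\textrm{and}\qquad y_i=b_ix_i.
\]
Then $y_0=b_0a_tz$ and $y_N=b_Na_uz'$, which proves (i). Moreover, $y_iy_{i-1}^{-1}\in B_{L+2}$.

Let $q_i$ be the density of $y_i$. We claim that
\begin{equation}\label{eq=diffuse}
 \|q_i\|_2\leq A_0e^{-\kappa t/4}.
\end{equation}
To prove this, perform the same construction with $z$ and $z'$ uniformly distributed on $B_{\rho t}$, and let $q_i'$ be the resulting density of $y_i$. Since $\nu$ and $\sigma$ are supported in $B_{\rho t}$ and have density at most $1$, we have
\[
 q_i\leq\mathrm{vol}(B_{\rho t})^2q_i'\leq e^{2v\rho t}q_i'.
\]
In the modified construction, the pair $(zk^{-1},z'k^{-1})$ is independent of $k$, because $B_{\rho t}$ is right $K$-invariant. Hence $y_i=b_iwk$, where $b_i$, $w$ and $k$ are independent and $\ell(w)\geq t/2$. By \eqref{eq=xi}, it follows that $\|q_i'\|_2\leq A_0e^{-\kappa t/2}$. As $2v\rho\leq2\gamma\leq\kappa/4$, the claim follows.

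Next, $y_iy_{i-1}^{-1}=b_i(x_iy_{i-1}^{-1})$, and $b_i$ is independent of $(x_i,y_{i-1})$ and has density at most $1$. Therefore the pair $(y_iy_{i-1}^{-1},y_{i-1})$ has a density $\theta_i$ on $G\times G$ with
\[
 \theta_i(b,y)\leq1_{B_{L+2}}(b)\,q_{i-1}(y).
\]
For $b\in B_{L+2}$, write $\Phi(b,\omega)=m(b)+\Phi_0(b,\omega)$, where $m(b)=\int\Phi(b,\cdot)\,d\mu$. Then, almost everywhere,
\[
 \Psi(\omega)=\sum_{i=1}^N\iint\theta_i(b,y)m(b)\,dy\,db+\sum_{i=1}^N\int_{B_{L+2}}\int_G\theta_i(b,y)\Phi_0(b,y\omega)\,dy\,db.
\]
The first sum is at most $N\|\Phi\|_{L,1}$. In the second sum, we apply \eqref{eq=mixing} to $\theta_i(b,\cdot)$ for each $b$ and use \eqref{eq=diffuse}. Its norm in $L^2(\Omega)$ is then at most
\[
 N\,\mathrm{vol}(B_{L+2})\,A_1A_0^{2/p}e^{-2\gamma t}\,\|\Phi\|_{L,2}.
\]
Since $N\leq17t$, this proves (ii).
\end{proof}

\section{From measurable to square integrable cocycles}\label{sec=square}

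In this section we prove the following result.

\begin{prp}\label{prp=square}
Every cocycle $\alpha\colon G\times\Omega\to H$ is cohomologous to a square integrable cocycle.
\end{prp}

For $M>0$, put
\[
 \epsilon(\alpha,M)=\sup_{g\in B_3}\mu\{\omega\mid|\alpha(g,\omega)|>M\}.
\]
The next lemma makes this quantity much smaller, at the price of a moderate increase of $M$. It is essential that the cocycle is changed only on a small set.

\begin{lem}\label{lem=correction}
There is an integer $t\geq1$ such that the following holds with $Q=112t$. If $\alpha$ is a cocycle and $\epsilon(\alpha,M)\leq\epsilon\leq\frac1{320t}$, then there is a Borel map $j\colon\Omega\to G$ with
\[
 \mu\{j\neq e\}\leq2t\epsilon\qquad\textrm{and}\qquad\epsilon(\alpha^j,QM)\leq Q^{-3}\epsilon.
\]
\end{lem}
\begin{proof}
Choose an integer $t\geq4/\rho$ so large that $\eta=400A(1)^2e^{-2\gamma t}$ satisfies $3\eta\leq(112t)^{-3}$. Put $R=16tM$. For $g\in B_3$, let
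\[
 f_g(\omega)=(\lambda_t\otimes\lambda_t)\{(x,x')\mid d_\omega(x,x'g)>R\}.
\]
We apply Proposition \ref{prp=chain} with $L=1$, $u=t$ and $\sigma=\nu*\delta_g$, taking for $\Phi$ the indicator function of $\{|\alpha|>M\}$. Here $N=16t$. By \eqref{eq=chain}, if $d_\omega(y_0,y_N)>R$, then $\Phi(y_iy_{i-1}^{-1},y_{i-1}\omega)=1$ for some $i$. Hence $f_g\leq\Psi$. Since $N\|\Phi\|_{1,1}\leq\frac1{20}$ and $\|\Phi\|_{1,2}^2\leq\epsilon$, Chebyshev's inequality gives
\begin{equation}\label{eq=fg}
 \mu\{f_g>\tfrac1{10}\}\leq\eta\epsilon\quad\textrm{for all }g\in B_3.
\end{equation}

Let $\Omega_1=\{f_e\leq\frac1{10}\}$. By Fubini's theorem and the selection theorem, there is a Borel map $j_0\colon\Omega\to G$, equal to $e$ outside $\Omega_1$, such that
\begin{equation}\label{eq=centre}
 \lambda_t\{x\mid d_\omega(j_0(\omega),x)>R\}\leq\tfrac1{10}\quad\textrm{for }\omega\in\Omega_1.
\end{equation}
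Fix $g\in B_3$, and suppose that $\omega\in\Omega_1$, $g\omega\in\Omega_1$ and $f_g(\omega)\leq\frac1{10}$. By \eqref{eq=fg}, this holds outside a set of measure at most $3\eta\epsilon$. For a set of pairs $(x,x')$ of $\lambda_t\otimes\lambda_t$-measure at least $\frac7{10}$, the three numbers
\[
 d_\omega(j_0(\omega),x),\qquad d_\omega(x,x'g),\qquad d_\omega(x'g,j_0(g\omega)g)=d_{g\omega}(x',j_0(g\omega))
\]
are at most $R$. Therefore
\begin{equation}\label{eq=threeR}
 d_\omega(j_0(\omega),j_0(g\omega)g)\leq3R.
\end{equation}

We now move the base point only where this is necessary. Let
\[
 U=\{\omega\mid d_\omega(e,j_0(\omega))>2R\}\subset\Omega_1,
\]
and put $j=j_0$ on $U$ and $j=e$ elsewhere. Then $d_\omega(j(\omega),j_0(\omega))\leq2R$ for all $\omega$. By \eqref{eq=equivariance} and \eqref{eq=move}, inequality \eqref{eq=threeR} implies $|\alpha^j(g,\omega)|\leq7R=QM$. This shows that $\epsilon(\alpha^j,QM)\leq3\eta\epsilon\leq Q^{-3}\epsilon$.

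It remains to estimate $\mu(U)$. Every $x$ in the support of $\lambda_t$ lies in $B_{t+2}\subset B_{3t}$, so it is a product of $t$ elements of $B_3$. Hence $\mu\{|\alpha(x,\cdot)|>tM\}\leq t\epsilon$. On the other hand, if $\omega\in U$, then \eqref{eq=centre} shows that $|\alpha(x,\omega)|=d_\omega(x,e)>R\geq tM$ for all $x$ in a set of $\lambda_t$-measure at least $\frac9{10}$. By Fubini's theorem, $\frac9{10}\mu(U)\leq t\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp=square}]
For $g\in B_3$ and $b\in B_1$, we have $|\alpha(g,\omega)|\leq|\alpha(gb^{-1},b\omega)|+|\alpha(b,\omega)|$. Integrating over $b$, we obtain
\[
 \epsilon(\alpha,M)\leq2\int_{B_4}\mu\{|\alpha(b,\cdot)|>M/2\}\,db,
\]
which tends to $0$ as $M\to\infty$. Let $t$ and $Q$ be as in Lemma \ref{lem=correction}, put $\epsilon=\frac1{320t}$, and fix $M$ with $\epsilon(\alpha,M)\leq\epsilon$.

Applying the lemma repeatedly, we get cocycles $\alpha_0=\alpha,\alpha_1,\alpha_2,\dots$ and Borel maps $\varphi_n\colon\Omega\to H$ such that $\alpha_{n+1}(g,\omega)=\varphi_n(g\omega)\alpha_n(g,\omega)\varphi_n(\omega)^{-1}$ and
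\[
 \epsilon(\alpha_n,Q^nM)\leq Q^{-3n}\epsilon,\qquad\mu\{\varphi_n\neq e\}\leq2tQ^{-3n}\epsilon.
\]
The set $E_n=\bigcup_{m\geq n}\{\varphi_m\neq e\}$ has measure at most $4tQ^{-3n}\epsilon$. Outside the null set $\bigcap_nE_n$, the sequence $\varphi_n(\omega)\cdots\varphi_0(\omega)$ is eventually constant. Let $\varphi(\omega)$ be its final value, and put $\varphi=e$ on the null set. The cocycle $\beta(g,\omega)=\varphi(g\omega)\alpha(g,\omega)\varphi(\omega)^{-1}$ coincides with $\alpha_n(g,\omega)$ whenever $\omega$ and $g\omega$ lie outside $E_n$. Hence
\[
 \epsilon(\beta,Q^nM)\leq(1+8t)Q^{-3n}\epsilon\quad\textrm{for all }n\geq0.
\]
Since $\sum_nQ^{2n}Q^{-3n}<\infty$, the cocycle $\beta$ is square integrable.
\end{proof}

\section{Linear growth}\label{sec=linear}

Square integrability controls $\alpha(g,\cdot)$ for one $g$ at a time. We now pass to an estimate that holds for all $g$ at once.

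\begin{prp}\label{prp=linear}
Put $C=720\,\mathrm{vol}(B_2)/\rho$ and $c=\gamma/4$. Let $\alpha\colon G\times\Omega\to H$ be a square integrable cocycle, and let $\chi>\chi_1(\alpha)$. Then there are Borel maps $j\colon\Omega\to G$ and $T\colon\Omega\to[0,\infty]$ with $\int e^{cT}d\mu<\infty$ such that
\[
 |\alpha^j(g,\omega)|\leq C\chi\,(\ell(g)+T(\omega))\quad\textrm{for all }g\in G\textrm{ and }\omega\in\Omega.
\]
In particular, $\chi(\alpha)\leq C\chi_1(\alpha)$.
\end{prp}
\begin{proof}
Let $\Phi=|\alpha|$. As $\chi>\chi_1(\alpha)$, we can fix $L\geq1$ with $\|\Phi\|_{L,1}\leq\chi L$. Let $\mathcal D$ be the set of powers of $2$ that are at least $\max(L,4/\rho)$, and put $D=18\,\mathrm{vol}(B_2)\chi$. For $t\in\mathcal D$ and $u\in\{t,2t\}$, define
\[
 \Delta_{t,u}(g,\omega)=\iint d_\omega(x,x'g)\,d\lambda_t(x)\,d\lambda_u(x').
\]
The proof has three steps.

\smallskip
\underline{Step 1}. There is a Borel function $T\colon\Omega\to\mathcal D\cup\{\infty\}$ with $\int e^{cT}d\mu<\infty$ such that
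\begin{equation}\label{eq=uniform}
 \Delta_{t,u}(g,\omega)\leq Dt\quad\textrm{if }t\in\mathcal D,\ t\geq T(\omega),\ u\in\{t,2t\}\textrm{ and }\ell(g)\leq\rho t/2.
\end{equation}

Fix $t\in\mathcal D$. Cover $B_{\rho t/2}$ by at most $e^{v\rho t/2}\leq e^{\gamma t}$ sets $B_1g_m$ with $g_m\in B_{\rho t/2}$. Let $\sigma_m$ be the uniform probability measure on $B_2g_m\subset B_{\rho t}$, and let $\Psi_{m,u}$ be the function that Proposition \ref{prp=chain} associates with $\sigma_m$, $u$ and $\Phi$. If $g\in B_1g_m$, then $\nu*\delta_g\leq\mathrm{vol}(B_2)\sigma_m$. Together with \eqref{eq=chain}, this gives
\[
 \Delta_{t,u}(g,\omega)\leq\mathrm{vol}(B_2)\,\Psi_{m,u}(\omega)\quad\textrm{for all }g\in B_1g_m\textrm{ and }\omega\in\Omega.
\]
Let $E_t$ be the set on which $\Psi_{m,u}>18\chi t$ for some $m$ and $u$. We have $N\|\Phi\|_{L,1}\leq(16t/L+1)\chi L\leq17\chi t$. By Proposition \ref{prp=chain} and Chebyshev's inequality,
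\[
 \mu(E_t)\leq2e^{\gamma t}\,\frac{A(L)^2e^{-2\gamma t}\|\Phi\|_{L,2}^2}{(\chi t)^2}=O(e^{-\gamma t}).
\]
Let $T(\omega)$ be the least $t\in\mathcal D$ such that $\omega\notin E_{t'}$ for all $t'\in\mathcal D$ with $t'\geq t$, and put $T(\omega)=\infty$ if there is no such $t$. Then \eqref{eq=uniform} holds. For $t\in\mathcal D$, we have $\mu\{T\geq2t\}=O(e^{-\gamma t})$. Since $2c<\gamma$, the function $e^{cT}$ is integrable.

\smallskip
\underline{Step 2}. Choice of the base point.

Let $S(\omega)$ be the least $t\in\mathcal D$ such that
\begin{equation}\label{eq=weak}
 \Delta_{t',2t'}(e,\omega)\leq2Dt'\quad\textrm{for all }t'\in\mathcal D\textrm{ with }t'\geq t,
\end{equation}
again with value $\infty$ if there is none. Put $j(\omega)=e$ if $S(\omega)=\infty$. On each set $\{S=t\}$, condition \eqref{eq=weak} and the selection theorem allow us to define $j$ in a Borel way so that
\[
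 \int d_\omega(j(\omega),x)\,d\lambda_{2S(\omega)}(x)\leq2DS(\omega).
\]
Let $t\in\mathcal D$ with $t\geq2S(\omega)$. We pass from $\lambda_{2S(\omega)}$ to $\lambda_t$ through the intermediate dyadic scales, using the triangle inequality and \eqref{eq=weak}. This gives
\begin{equation}\label{eq=base}
 \int d_\omega(j(\omega),x)\,d\lambda_t(x)\leq2D\Big(S(\omega)+2S(\omega)+\dots+\frac t2\Big)\leq2Dt.
\end{equation}

\smallskip
\underline{Step 3}. The function $T$ at one point controls $S$ on the whole orbit.

Let $g\in G$ and suppose that $T(\omega)<\infty$. Let $t$ be the least element of $\mathcal D$ with $t\geq\max(T(\omega),2\ell(g)/\rho)$. Then
\[
 t\leq T(\omega)+4\ell(g)/\rho.
\]
Let $t'\in\mathcal D$ with $t'\geq t$. By \eqref{eq=equivariance}, the triangle inequality through a third point of law $\lambda_{t'}$, and \eqref{eq=uniform},
\begin{align*}
 \Delta_{t',2t'}(e,g\omega)&=\iint d_\omega(xg,x'g)\,d\lambda_{t'}(x)\,d\lambda_{2t'}(x')\\
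 &\leq\Delta_{t',t'}(g,\omega)+\Delta_{t',2t'}(g,\omega)\leq2Dt'.
\end{align*}
Hence $S(g\omega)\leq t$. By \eqref{eq=uniform}, we also have $S(\omega)\leq t$. We may therefore apply \eqref{eq=base} at scale $2t$ to both $\omega$ and $g\omega$. For all $x,x'\in G$, we have
\[
 |\alpha^j(g,\omega)|\leq d_\omega(j(\omega),x)+d_\omega(x,x'g)+d_{g\omega}(x',j(g\omega)).
\]
Integrating with respect to $\lambda_{2t}\otimes\lambda_{2t}$, we obtain
\[
 |\alpha^j(g,\omega)|\leq4Dt+\Delta_{2t,2t}(g,\omega)+4Dt\leq10Dt\leq C\chi\,(\ell(g)+T(\omega)).
\]

Finally, this estimate implies $\chi(\alpha)=\chi(\alpha^j)\leq C\chi$ for every $\chi>\chi_1(\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm=growth}]
Suppose first that $\Lambda=G$. By Proposition \ref{prp=square}, we may assume that $\alpha$ is square integrable. Then $\chi(\alpha)$ is finite by Proposition \ref{prp=linear}. If $\chi>\chi(\alpha)$, then $\chi>\chi_1(\alpha)$ by \eqref{eq=meanrate}, and the same proposition gives \eqref{eq=main}.

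Now let $\Lambda=\Gamma$ be a lattice. Choose a Borel section $\tau\colon G/\Gamma\to G$, and let $w(g,z)=\tau(gz)^{-1}g\tau(z)\in\Gamma$ be the return cocycle. The induced action $g(z,\omega)=(gz,w(g,z)\omega)$ of $G$ on $G/\Gamma\times\Omega$ is ergodic and preserves the product probability measure. It carries the cocycle
\[
 \widetilde\alpha(g,(z,\omega))=\alpha(w(g,z),\omega).
\]
The quantity $|\ell(w(g,z))-\ell(g)|\leq\ell(\tau(z))+\ell(\tau(gz))$ is bounded in probability, uniformly in $g$. By Fubini's theorem, it follows that $\chi(\widetilde\alpha)\leq\chi(\alpha)$.

Let $\chi>\chi(\widetilde\alpha)$. The first part of the proof provides a cocycle $\widetilde\beta$, obtained from $\widetilde\alpha$ by means of a map $\varphi$, and a function $\widetilde T$ satisfying \eqref{eq=main}. Fix $z\in G/\Gamma$ such that $e^{c\widetilde T(z,\cdot)}$ is integrable, and put $g_0=\tau(z)$. For $g\in\Gamma$, the element $g_0gg_0^{-1}$ fixes $z$, and $w(g_0gg_0^{-1},z)=g$. Hence
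\[
 \beta(g,\omega):=\varphi(z,g\omega)\alpha(g,\omega)\varphi(z,\omega)^{-1}=\widetilde\beta(g_0gg_0^{-1},(z,\omega))
\]
satisfies \eqref{eq=main} with $T=\widetilde T(z,\cdot)+2\ell(g_0)$. As this holds for every $\chi>\chi(\widetilde\alpha)$, we get
\begin{equation}\label{eq=induced}
 \chi(\widetilde\alpha)\leq\chi(\alpha)\leq C\chi(\widetilde\alpha)<\infty,
\end{equation}
and the theorem follows.
\end{proof}

\begin{rem}
The simplicity of $G$ was used only through \eqref{eq=mixing}. The same proof gives Theorem \ref{thm=growth} for cocycles of a connected semisimple Lie group with finite centre, without compact factors and of real rank at least $2$, provided that the coefficients of the mean zero functions in $L^2(\Omega)$ all lie in $L^p(G)$ for some $p<\infty$. The constants then also depend on $p$.
\end{rem}

\begin{proof}[Proof of Corollary \ref{cor=bounded}]
By Theorem \ref{thm=growth}, we may assume that the cocycle, which we call $\alpha$, satisfies \eqref{eq=main}. Let $dg$ be a Haar measure on $\Lambda$. For $A$ large enough, the Borel set
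\[
 \Omega_0=\Big\{\omega\;\Big|\;\int_\Lambda e^{2|\alpha(g,\omega)|-2A\ell(g)}dg<\infty\Big\}
\]
is conull. It is invariant by the cocycle identity. For $\omega\in\Omega_0$, the formula
\[
 \|\varphi(\omega)\xi\|^2=\int_\Lambda e^{-2A\ell(g)}\|\alpha(g,\omega)\xi\|^2dg
\]
defines a positive invertible operator $\varphi(\omega)$ on $\mathcal H$, which depends on $\omega$ in a Borel way. Put $\varphi=\mathrm{Id}$ outside $\Omega_0$. For $g'\in\Lambda$ and $\omega\in\Omega_0$, we have
\[
 \|\varphi(g'\omega)\alpha(g',\omega)\xi\|^2=\int_\Lambda e^{-2A\ell(g)}\|\alpha(gg',\omega)\xi\|^2dg\leq e^{2A\ell(g')}\|\varphi(\omega)\xi\|^2.
\]
The cocycle obtained from $\alpha$ by means of $\varphi$ therefore has the required bound.
\end{proof}

\section{Fixed point properties for cocycles}\label{sec=fixed}

Let $X\neq0$ be a separable Banach space. We give $\GL(X)$ the Borel structure of the strong operator topology, for which $\GL(X)$ and $\Aff(X)$ are standard Borel groups. The existence of an invariant section depends only on the cohomology class of a cocycle.

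A cocycle $\beta\colon\Lambda\times\Omega\to\Aff(X)$ defines an action of $\Lambda$ on the space $L^0(\Omega;X)$ of measurable maps by
\begin{equation}\label{eq=action}
 (g\cdot\xi)(g\omega)=\beta(g,\omega)\xi(\omega).
\end{equation}
The fixed points of this action are the invariant sections. We recall a standard continuity property.

\begin{lem}\label{lem=continuity}
For the topology of convergence in measure, $\Lambda$ acts on $L^0(\Omega;X)$ by homeomorphisms, and the orbit maps are continuous.
\end{lem}
\begin{proof}
Each $g$ preserves almost everywhere convergence, which gives the first assertion. The second one concerns only $\Lambda=G$, and it suffices to prove continuity at $e$. The orbit map of $\xi$ is measurable, so by Lusin's theorem its restriction to some compact set $F\subset G$ of positive measure is continuous. If $g_n\to e$, then $\mathrm{vol}(F\setminus Fg_n^{-1})\to0$. Hence every subsequence has a further subsequence along which $xg_n\in F$ for a fixed $x\in F$. Along it, $xg_n\cdot\xi\to x\cdot\xi$, and therefore $g_n\cdot\xi\to\xi$.
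\end{proof}

\begin{proof}[Proof of Theorem \ref{thm=isometric}]
Equip the group of affine isometries of $X$ with the length function $|h|=\|h(0)\|$. By Theorem \ref{thm=growth}, we may assume that our cocycle $\beta$ satisfies \eqref{eq=main}. Then
\[
 \|(g\cdot\xi)(g\omega)\|\leq\|\xi(\omega)\|+C\chi\,(\ell(g)+T(\omega)).
\]
Hence \eqref{eq=action} restricts to an affine isometric action on $L^2(\Omega;X)$. For $\xi$ in this space and $g$ in a compact set, the functions $\|(g\cdot\xi)(\cdot)\|^2$ are uniformly integrable. By Lemma \ref{lem=continuity} and Vitali's theorem, the action is continuous. The space $L^2(\Omega;X)$ is superreflexive, so Theorem \ref{thm=dldls} provides a fixed point.
\end{proof}

For Theorem \ref{thm=strong}, we linearise affine maps as in \cite{lafforgue}. Let $Z=X\oplus_2\R$. To an affine map $h(\xi)=a\xi+b$ in $\Aff(X)$ we associate the operator $\widehat h(\xi,r)=(a\xi+rb,r)$ on $Z$, and we put
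\[
 |h|=\log\max(\|\widehat h\|,\|\widehat h^{-1}\|).
\]
Recall that $|a|=\log\max(\|a\|,\|a^{-1}\|)$. Writing $h$ as the product of a translation and a linear map, we see that
\begin{equation}\label{eq=affine}
 |a|\leq|h|\leq|a|+\log(1+\|b\|)\qquad\textrm{and}\qquad\|b\|\leq e^{|h|}.
\end{equation}
The next lemma explains why no assumption on the translation part is needed.

\begin{lem}\label{lem=translation}
If $\alpha\colon\Lambda\times\Omega\to\Aff(X)$ is a cocycle with linear part $\alpha_{\mathrm{lin}}$, then $\chi(\alpha)\leq2C^2\chi(\alpha_{\mathrm{lin}})$.
\end{lem}
\begin{proof}
By \eqref{eq=induced}, it suffices to prove that $\chi(\alpha)\leq2C\chi(\alpha_{\mathrm{lin}})$ when $\Lambda=G$. Replacing $\alpha$ by a cohomologous cocycle changes neither growth rate. By Proposition \ref{prp=square}, we may thus assume that $\alpha$ is square integrable, and then so is $\alpha_{\mathrm{lin}}$. In view of Proposition \ref{prp=linear} and \eqref{eq=meanrate}, it is enough to show that $\chi_1(\alpha)\leq2\chi_1(\alpha_{\mathrm{lin}})$.

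Let $\chi>\chi_1(\alpha_{\mathrm{lin}})$, and fix $L$ such that $\|\alpha_{\mathrm{lin}}(g)\|_1\leq\chi L$ for all $g\in B_L$. Write an element $g\in G\setminus K$ as a product of $n=\lceil\ell(g)/L\rceil$ elements of $B_L$. Accordingly, $\alpha(g,\omega)=h_n\cdots h_1$, where each $h_i$ is distributed as $\alpha(g_i,\cdot)$ for some $g_i\in B_L$. Let $\Sigma$ be the sum of the lengths of the linear parts of the $h_i$. The linear part of $\alpha(g,\omega)$ has length at most $\Sigma$. By \eqref{eq=affine}, its translation part has norm at most $ne^{\Sigma}\max_ie^{|h_i|}$, and therefore
\[
 |\alpha(g,\omega)|\leq2\Sigma+\log(2n)+\max_i|h_i|.
\]
Using $\max_i|h_i|\leq(\sum_i|h_i|^2)^{1/2}$ and integrating, we get
\[
 \|\alpha(g)\|_1\leq2n\chi L+\log(2n)+\sqrt n\sup_{g'\in B_L}\|\alpha(g')\|_2.
\]
Hence $\chi_1(\alpha)\leq2\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm=strong}]
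Let $s$ and $(m_n)$ be given by Theorem \ref{thm=twostep}. Put $\chi=\min(s,c/4)/C$ and $\chi_0=\chi/(2C^2)$. If the linear part of $\alpha$ has growth rate less than $\chi_0$, then $\chi(\alpha)<\chi$ by Lemma \ref{lem=translation}. By Theorem \ref{thm=growth}, the cocycle $\alpha$ is cohomologous to a cocycle $\beta\colon\Lambda\times\Omega\to\Aff(X)$ with
\[
 \|\widehat\beta(g,\omega)\|\leq e^{s\ell(g)}W(\omega),\quad\textrm{where }W=e^{cT/4}\in L^4(\Omega).
\]

Consider the linear action \eqref{eq=action} of $\Lambda$ on $L^0(\Omega;Z)$ defined by $\widehat\beta$. As in the treatment of lattices in \cite{delasalle}, we allow a loss of integrability at each step, and we put
\[
 X_0=L^4(\Omega;Z),\qquad X_1=L^2(\Omega;Z),\qquad X_2=L^{4/3}(\Omega;Z).
\]
By H\"older's inequality, $\xi\mapsto g\cdot\xi$ defines operators $\pi_i(g)\colon X_i\to X_{i+1}$, for $i=0,1$, of norm at most $e^{s\ell(g)}\|W\|_4$. The maps $\pi_i$ are strongly continuous by Lemma \ref{lem=continuity} and Vitali's theorem, because $\|(g\cdot\xi)(g\omega)\|\leq e^{s\ell(g)}W(\omega)\|\xi(\omega)\|$. They form a two-step representation. Let $P$ be the operator given by Theorem \ref{thm=twostep}.

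Let $\xi_0\in X_0$ be the constant function $(0,1)$, and put $\eta_n=\pi_0(m_n)\xi_0$ and $\eta=P\xi_0$. For every $g\in\Lambda$, we have
\[
 g\cdot\eta_n=\pi(\delta_g*m_n)\xi_0\longrightarrow\eta
\]
in $X_2$, and hence in measure. Taking $g=e$, we see that $\eta_n\to\eta$ in measure. Lemma \ref{lem=continuity} now shows that $g\cdot\eta=\eta$ for all $g$. The last coordinate of every $\eta_n$ is equal to $1$, so $\eta=(\xi,1)$ for a measurable map $\xi\colon\Omega\to X$. This map is an invariant section of $\beta$.
\end{proof}

\end{document}
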